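\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\shE}{\mathscr{E}}
\newcommand{\shI}{\mathscr{I}}
\newcommand{\shL}{\mathscr{L}}
\newcommand{\lieh}{\mathfrak{h}}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
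\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Image}{Im}
\DeclareMathOperator{\Kernel}{Ker}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ver}{Ver}

\begin{document}

\title{The classification of varieties with free tangent sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the smooth proper varieties with free tangent sheaf over an algebraically closed field, in every dimension $n$ and every characteristic $p$. Each is a quotient $A/G$ of an abelian variety by a free action without translations, and $G$ is trivial for $p\geq 5$. For $p=3$ these varieties correspond bijectively to abelian varieties $C$ endowed with a finite multiset of lines in $H^1(C,\FF_3)$. For $p=2$ we give a normal form, and show that the groups $G$ are exactly the finite groups of exponent dividing four whose squares are central. The sharp bounds for $|G|$ are $3^{\lfloor n/2\rfloor}$ and $2^n$. Positive-dimensional examples with $b_1=0$, non-liftable examples, and non-abelian examples with reduced Picard scheme exist precisely for $p=2$.
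\end{abstract}

\maketitle
\tableofcontents

%===========================================================
\section*{Introduction}

Fix an algebraically closed field $k$ of characteristic $p\geq 0$. Following R\"ossler and Schr\"oer \cite{RS}, a smooth proper connected $k$-scheme is called a \emph{$T$-trivial variety} if its tangent sheaf is free. Abelian varieties have this property, and for $p=0$ nothing else does. For $p=2$ and $p=3$ there are further examples, the first being bielliptic surfaces that go back to Igusa \cite{Igusa}.

Mehta and Srinivas \cite{MS} proved that an ordinary projective $T$-trivial variety has a finite \'etale covering by an abelian variety, and asked whether ordinarity is needed. Ejiri and Yoshikawa \cite{EY} extended their theorem to Frobenius split varieties with numerically flat tangent sheaf. Li \cite{Li} showed that ordinary $T$-trivial varieties are abelian for $p\geq 3$, and conjectured that all $T$-trivial varieties are abelian for $p\geq 5$. Joshi \cite{Joshi} confirmed this for surfaces. He also proved that for ordinary varieties in characteristic two the covering group can be taken of exponent two.

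The closest earlier result is the main theorem of \cite{RS}, their Theorem 3.8. It concerns a non-abelian $T$-trivial variety that is assumed to be the image of an abelian variety $A$ under a finite separable morphism. The conclusion is that $p\leq 3$, that $A$ is non-simple and has a point of order $p$, and that $A$ has a supersingular quotient if $p=3$. Several questions remain:

\begin{enumerate}
\item Can the assumption be dropped, and can these necessary conditions be replaced by a description of all $T$-trivial varieties?
\item Which covering groups occur, and how large can they be?
\item Are there $T$-trivial varieties of positive dimension with $b_1=0$, as asked in \cite{RS}, Section 5? Does a reduced Picard scheme force a $T$-trivial variety to be abelian, as suggested by Li (see \cite{Joshi}, Section 2)? Do all $T$-trivial varieties lift to characteristic zero?
\end{enumerate}

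We answer all of them. For $p\in\{2,3\}$ write $E$ for the unique supersingular elliptic curve. For $p=3$ it has an automorphism $\omega$ of order three. Given an abelian variety $C$ and a class $\chi\in H^1(C,\FF_3)$, we can use $\omega$ to twist the constant family $E\times C$, and obtain a family of elliptic curves $E_\chi\ra C$.

\begin{maintheorem}
(See Thms.\ \ref{odd} and \ref{two}.)
The $T$-trivial varieties are the following:
\begin{enumerate}
\item For $p\geq 5$, the abelian varieties.
\item For $p=3$, the fiber products $E_{\chi_1}\times_C\ldots\times_CE_{\chi_s}$, where $C$ is an abelian variety, $s\geq 0$, and the $\chi_j\in H^1(C,\FF_3)$ are non-zero. The pair consisting of $C$ and the multiset of lines $\FF_3\chi_j$ is a complete isomorphism invariant.
\item For $p=2$, the quotients $(B\times E^s)/G$, where the finite group $G$ acts on $E^s$ through the kernel of $\GL_s(\End(E))\ra\GL_s(\FF_4)$, and acts freely on an abelian variety $B=(B_1\times\ldots\times B_r)/K$ by sign changes followed by translations. The finite subgroup scheme $K$ is subject to the explicit condition \eqref{kernel condition}.
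\end{enumerate}
\end{maintheorem}

In particular, each $T$-trivial variety has a canonical presentation $X=A/G$, where $G$ acts freely and without translations on an abelian variety $A$. We call $G$ the \emph{holonomy group}. In contrast to the ordinary case, it may be non-commutative.

\begin{maintheorem}
(See Thms.\ \ref{groups} and \ref{bounds}.)
The holonomy groups of $T$-trivial varieties are exactly the elementary abelian $3$-groups for $p=3$, and exactly the finite groups satisfying the laws
$$
g^4=1\quad\text{and}\quad g^2h=hg^2
$$
for $p=2$. In each dimension $n\geq 2$, the largest order that occurs is $3^{\lfloor n/2\rfloor}$ and $2^n$, respectively.
\end{maintheorem}

Over an arbitrary ground field, the covering $A\ra X$ descends without constant field extension (Corollary \ref{descent}). This settles another question from \cite{RS}, Section 5. In characteristic two, the list in Theorem A takes a particularly simple form if one disregards purely inseparable morphisms:

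\begin{maintheorem}
(See Thm.\ \ref{homeomorphism}.)
Suppose $p=2$, and let $G$ act freely and without translations on an abelian variety $A$. Then $A/G$ admits a finite universal homeomorphism onto a $T$-trivial variety if and only if $G$ satisfies the above laws and $\Image(1-\bar g^2)$ is supersingular for the linear part $\bar g$ of every $g\in G$.
\end{maintheorem}

The classification shows that all phenomena in question (iii) are confined to a single prime:

\begin{maintheorem}
(See Thm.\ \ref{applications}.)
For $p\geq 3$, every $T$-trivial variety of positive dimension has $b_1>0$ and lifts projectively to characteristic zero. It is abelian if its Picard scheme is reduced, and also if it lifts to $W_2(k)$. For $p=2$, each of these four statements fails in every dimension $n\geq 3$.
\end{maintheorem}

The proof of Theorem A has two parts. The first produces an \'etale covering by an abelian variety (Theorem \ref{covering}). This answers the question of Mehta and Srinivas, and together with \cite{RS} it already gives Li's Conjecture. We work over a finite field and find the Tate module of a $p$-divisible group inside Nori's fundamental group scheme, by adapting an argument of Gl\"ockner and Willis \cite{GW} on contraction groups. A uniform bound for rational points then controls its monodromy.

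The second part determines the finite groups of automorphisms that act trivially on $\Lie(A)$. We replace the Weil numbers used in \cite{RS}, Theorem 2.1 by a comparison of degrees. The cases of equality in this comparison yield integral idempotents, which split off the factor $E^s$. A converse comes from a construction with Dieudonn\'e lattices.

Here is the plan of the paper. Section \ref{Generalities} gathers preliminaries. Sections \ref{Points} and \ref{Coverings} contain the first part of the proof, and Section \ref{Automorphisms} the second. The classification is carried out in Section \ref{Classification}, the holonomy groups are determined in Section \ref{Holonomy}, and Section \ref{Applications} gives the applications.

%===========================================================
\section{Generalities}
\label{Generalities}

Unless stated otherwise, $k$ is algebraically closed of characteristic $p>0$, and $\ell\neq p$ is a prime. Over other ground fields, connectedness in the definition of $T$-trivial varieties is replaced by $h^0(\O_X)=1$. We take the following facts from \cite{RS}, Propositions 3.2, 3.3, 3.5 and 3.6. The second is due to Mehta and Srinivas.

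\begin{itemize}
\item[(T1)] $T$-triviality is insensitive to ground field extension, and passes to connected finite \'etale coverings. If a surjection between $T$-trivial varieties is smooth with connected fibers, then the fibers are $T$-trivial.
\item[(T2)] The Albanese map of a $T$-trivial variety is smooth and surjective, with connected fibers.
\item[(T3)] An $n$-dimensional $T$-trivial variety is abelian if and only if $b_1=2n$.
\end{itemize}

We also need the positivity of intersection products on a smooth proper variety with globally generated tangent sheaf (\cite{Fulton}, Section 12.2). In a product of effective cycles, the contribution of each distinguished variety is represented by an effective cycle. Hence effective divisors are nef. Moreover, suppose that $W$ is a component of codimension $r$ in an intersection of effective divisors $D_1,\ldots,D_r$, with intersection multiplicity $m$. Then
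\begin{equation}
\label{positivity}
m\,(W\cdot W')\leq (D_1\cdots D_r\cdot W')
\end{equation}
for every $r$-dimensional subvariety $W'$.

\begin{lemma}
\label{projective}
Every $T$-trivial variety $X$ is projective.
\end{lemma}

\begin{proof}
Cover $X$ by finitely many non-empty affine open sets $U_i$. Their reduced complements $D_i$ are effective divisors, hence nef. Let $W\subset X$ be a subvariety of dimension $d\geq 1$, and choose $i$ with $W\cap U_i\neq\varnothing$. This intersection is affine, so $D_i|W$ is big. Thus $D=\sum D_j$ satisfies $D^d\cdot W\geq D_i^d\cdot W>0$, and is ample by the Nakai--Moishezon Criterion.
\end{proof}

For an abelian variety $A$, the symbol $\Aut(A)$ denotes the automorphisms that respect the group law. Each automorphism of the underlying scheme has the form $g(x)=\bar g(x)+c$, with \emph{linear part} $\bar g\in\Aut(A)$. A \emph{hyperelliptic variety} is a quotient $A/G$ by a finite group that acts freely and contains no non-trivial translation. We allow $G=1$, and the notation $A/G$ for a hyperelliptic variety always refers to such a presentation.

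\begin{lemma}
\label{hyperelliptic}
\begin{enumerate}
\item A variety with a finite \'etale covering by an abelian variety is hyperelliptic.
\item If $X=A/G$ is hyperelliptic, then $\pi_1(A)$ is the largest open abelian subgroup of $\pi_1(X)$. In particular, $X$ determines the covering $A\ra X$ and the holonomy group $G$.
\item Let a finite group $H$ act freely on an abelian variety $A$. The holonomy group of the quotient is the image of $H$ in $\Aut(A)$. The quotient is $T$-trivial if and only if this image acts trivially on $\Lie(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Serre--Lang Theorem, the Galois closure of a covering as in (i) is an abelian variety. Dividing by the translations in the Galois group gives (i), and also the first statement in (iii).

An element of an open abelian subgroup of $\pi_1(X)$ centralizes an open subgroup of $\pi_1(A)$. Its image in $G$ therefore acts trivially on the $\ell$-adic Tate module, and must be trivial. This gives (ii).

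Finally, the global vector fields on the quotient by $H$ form the space $\Lie(A)^H$. They generate the tangent sheaf exactly when this is all of $\Lie(A)$.
\end{proof}

%===========================================================
\section{Counting rational points}
\label{Points}

The following estimate depends only on the dimension and the ground field, so it holds uniformly in towers of \'etale coverings. It is a variant of the reverse Khovanskii--Teissier inequality, which Jiang and Li \cite{JL} proved by counting leading exponents of sections. We combine such a count with the differentiation of sections, a technique familiar from \cite{EKL}.

\begin{proposition}
\label{point bound}
Every $n$-dimensional $T$-trivial variety over $\FF_q$ has at most $n!\,4^n(q+1)^n$ rational points.
\end{proposition}

\begin{proof}
We may assume $n\geq 1$. Let $X$ be the base-change to $k=\overline{\FF}_q$. The number in question is $\Delta\cdot\Delta'$, where $\Delta,\Delta'\subset X\times X$ are the diagonal and the graph of Frobenius. Choose a very ample $\shL$ with $H^1(X,\shL)=0$, a non-zero section $u$ of $\shL$, and a basis $t_1,\ldots,t_n$ of $H^0(X,\Omega^1_X)$. For the ideal $\shI$ of the diagonal, this gives
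$$
\bigoplus_{m\geq 0}\shI^m/\shI^{m+1}=\O_X[t_1,\ldots,t_n].
$$

Let $d$ be a large integer. A non-zero section $s$ of $\shL^d\boxtimes\shL^d$ has an initial form $\sum_{|\gamma|=m}c_\gamma t^\gamma$ along $\Delta$, with $c_\gamma\in H^0(X,\shL^{2d})$. Write $\nu(s)$ for the lexicographically smallest $\gamma$ with $c_\gamma\neq 0$. Order the exponents first by degree and then lexicographically. Then $\nu$ defines a filtration on the space of sections, and each graded piece embeds into $H^0(X,\shL^{2d})$.

Let $a_i$ be the largest $i$-th coordinate among the finitely many values of $\nu$. Serre vanishing for $\shI^2$ shows that every unit vector is a value, so $a_i\geq 1$. Hence $\nu$ takes at most $2^na_1\cdots a_n$ values, and
\begin{equation}
\label{lower}
h^0(\shL^d)^2\leq 2^na_1\cdots a_n\cdot h^0(\shL^{2d}).
\end{equation}

Fix $i$, and choose $s$ such that $\alpha=\nu(s)$ has $\alpha_i=a_i$. Let $\beta$ arise from $\alpha$ by replacing the $i$-th coordinate with zero. The sheaf of differential operators $\shL^d\ra\shL^{d+1}$ of order less than $|\beta|$ is a successive extension of copies of $\shL$, so its first cohomology vanishes. Thus there is a global operator $\partial$ of order $|\beta|$ whose symbol $\Sym^{|\beta|}(\Omega^1_X)\ra\shL$ sends $t^\beta$ to $u$ and all other monomials to zero.

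Apply $\partial$ to $s$ in the second variable. The result is a section $s_i$ of $\shL^d\boxtimes\shL^{d+1}$ that vanishes to order at least $a_i$ along $\Delta$, and whose term of degree $a_i$ is
$$
f_i=u\sum_{\gamma}\binom{\gamma}{\beta}c_\gamma t^{\gamma-\beta}.
$$
Since $\binom{\alpha}{\beta}=1$, the smallest monomial in $f_i$ is $t_i^{a_i}$.

It follows that $k(X)[t_1,\ldots,t_n]/(f_1,\ldots,f_n)$ is spanned by the $t^\gamma$ with $\gamma_i<a_i$ for all $i$. So the $f_i$ form a homogeneous system of parameters. Therefore $\Delta$ is a component of the intersection of the divisors $s_i=0$, with multiplicity $a_1\cdots a_n$. Now \eqref{positivity}, applied on $X\times X$, yields
$$
a_1\cdots a_n\,(\Delta\cdot\Delta')\leq (d+q(d+1))^n\,c_1(\shL)^n.
$$
By \eqref{lower} and asymptotic Riemann--Roch,
$$
a_1\cdots a_n\geq \frac{c_1(\shL)^n}{n!\,4^n}\,d^n+o(d^n).
$$
The assertion follows as $d\to\infty$.
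\end{proof}

%===========================================================
\section{Coverings by abelian varieties}
\label{Coverings}

This section is devoted to the following result:

\begin{theorem}
\label{covering}
Every $T$-trivial variety over an algebraically closed field is hyperelliptic.
\end{theorem}

In characteristic zero this is \cite{RS}, Corollary 3.7. The essential case is $k=\overline{\FF}_p$, which we assume until the last paragraph of the section. Let $X$ be $T$-trivial of dimension $n\geq 1$. Choose a model over some $\FF_q$ that has a rational point $x$, and write $\Phi:X\ra X$ for the resulting $k$-linear Frobenius.

Let $\Pi$ be Nori's fundamental group scheme of $(X,x)$, and $Y\ra X$ the universal $\Pi$-torsor \cite{Nori}. Forming associated bundles identifies the finite-dimensional representations of $\Pi$ with the full subcategory of \emph{essentially finite} locally free sheaves. By \cite{BdS}, these are the locally free sheaves that become free after pullback along some proper surjection.

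The group scheme $\Pi$ is profinite, and its quotient by the identity component $\Pi^0$ is $\pi_1(X,x)$. Both $\Pi$ and $Y$ are defined over $\FF_q$ (\cite{Nori}, Chapter II, Proposition 5). Write $\varphi:\Pi\ra\Pi$ for the $k$-linear Frobenius. The Frobenius of $Y$ covers $\Phi$ and is equivariant along $\varphi$, so $\Phi^*$ corresponds to restriction along $\varphi$. Note that $\varphi$ is bijective on $\Pi/\Pi^0$, and that each finite-dimensional representation is trivial on $\varphi^m\Pi^0$ for $m\gg 0$.

In what follows, subgroups of $\Pi$ are closed subgroup schemes. Homogeneous spaces are limits of those at finite level, and the index of a subgroup is the dimension of the coordinate ring of the homogeneous space. A subgroup of finite index is the preimage of a subgroup in a finite quotient.

\begin{lemma}
\label{frobenius}
The map $\varphi$ is a closed embedding, and $\Phi^m:X\ra X$ is the fiber bundle associated with $\Pi/\varphi^m\Pi$. In particular, $[\Pi^0:\varphi\Pi^0]=q^n$.
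\end{lemma}

\begin{proof}
Essentially finite sheaves are stable under extensions, because each class in $H^1(\O)$ on a proper variety is killed by Frobenius and Artin--Schreier coverings.

Let $\shE$ be essentially finite. The graded algebra attached to the diagonal ideal on $X\times_{\Phi,X,\Phi}X$ is $\O_X[t_1,\ldots,t_n]/(t_1^q,\ldots,t_n^q)$, where the $t_i$ form a basis of global one-forms. Hence $\Phi^*\Phi_*\shE$ is a successive extension of copies of $\shE$. So this sheaf is essentially finite, and therefore $\Phi_*\shE$ is as well.

The surjection $\Phi^*\Phi_*\shE\ra\shE$ now shows that $\varphi$ is a closed embedding (\cite{DM}, Proposition 2.21). Being right adjoint to $\Phi^{m*}$, the functor $\Phi^m_*$ corresponds to induction from $\varphi^m\Pi$. Thus the algebra $\Phi^m_*\O_X$ corresponds to the coordinate ring of $\Pi/\varphi^m\Pi$. The last assertion holds because $\varphi$ is bijective on $\Pi/\Pi^0$.
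\end{proof}

\begin{lemma}
\label{cohomological dimension}
For each subgroup $K\subset\Pi^0$ we have $H^a(K,k)=0$ for $a\gg 0$.
\end{lemma}

\begin{proof}
Let $\tilde X=Y/\Pi^0$ be the universal pro-\'etale covering. We have
$$
\Pi/\varphi^m\Pi^0=\Pi/\Pi^0\times\Pi/\varphi^m\Pi.
$$
So by Lemma \ref{frobenius}, the scheme $Y$ is the limit of the $\tilde X\times_{X,\Phi^m}X$, that is, the perfection of $\tilde X$. For a finite \'etale covering $X'$, the vector space $H^b(X',\O_{X'})$ is finite-dimensional, and hence surjects onto its direct limit under Frobenius. Passing to the limit over $X'$, we see that $H^b(\tilde X,\O_{\tilde X})\ra H^b(Y,\O_Y)$ is surjective.

Let $C^\bullet$ be the alternating \v{C}ech complex of $\O_Y$ for the preimage of a finite affine open covering of $X$. By the above, every cohomology class is represented by a $K$-invariant cocycle. Choosing such representatives for a basis gives a quasi-isomorphism of complexes of $K$-modules
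$$
\bigoplus_b H^b(Y,\O_Y)[-b]\longrightarrow C^\bullet,
$$
with trivial action on the left. Hence $H^a(K,k)$ is a direct summand of the hypercohomology $H^a(K,C^\bullet)$.

The terms of $C^\bullet$ are $K$-acyclic. Indeed, faithfully flat base-change along the torsor reduces this to the coordinate ring of $\Pi$. That case is a limit of the statement that the regular representation of a finite group scheme is injective over each subgroup. Thus the hypercohomology is computed by the bounded complex $(C^\bullet)^K$.
\end{proof}

\begin{proposition}
\label{tate module}
There is a non-trivial central subgroup $N\subset\Pi^0$ that is normal in $\Pi$, satisfies $\varphi N\subset N$, and is the Tate module of a $p$-divisible group.
\end{proposition}

\begin{proof}
Step 1 below transfers \cite{GW}, Proposition 4.1 to group schemes. The pigeonhole argument in Step 2 is borrowed from the theory of stratified bundles, compare \cite{EM}.

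\medskip\noindent
\textbf{Step 1:} \emph{Construction of $N$.}
The kernel of the action of $\Pi^0$ on the finite scheme $\Pi/\varphi^m\Pi$ has finite index in $\Pi^0$. It is the largest subgroup of $\varphi^m\Pi^0$ that is normal in $\Pi$. Write it as $\varphi^mN_m$, where $N_m\subset\Pi^0$ has finite index. A subgroup $H\subset\Pi$ is normal as soon as $\varphi H$ is. So maximality gives
$$
N_{m+1}\subset N_m\quad\text{and}\quad\varphi N_{m+1}\subset N_m.
$$
Suppose $N_m=\varphi H$ for some $H\subset\Pi^0$. Then $H\subset N_{m+1}\subset N_m=\varphi H$. This is impossible, because $[\Pi^0:\varphi H]=q^n[\Pi^0:H]$ is finite. Thus no $N_m$ lies in $\varphi\Pi^0$.

The ideal of $\varphi\Pi^0\subset\Pi^0$ is finitely generated, so the intersection $N=\bigcap N_m$ does not lie in $\varphi\Pi^0$ either. In particular $N\neq 1$. By construction $N$ is defined over $\FF_q$, we have $\varphi N\subset N$, and all $\varphi^mN$ are normal in $\Pi$.

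Let $P$ be a finite quotient of $\Pi^0$ defined over $\FF_q$, and $\bar N\subset P$ the image of $N$. Then
$$
[\bar N:\varphi\bar N]=|\Kernel(\varphi|\bar N)|\leq|\Kernel(\varphi|P)|=[P:\varphi P]\leq q^n.
$$
Consequently $N/\varphi N$ is finite.

\medskip\noindent
\textbf{Step 2:} \emph{The subgroup $N$ is central in $\Pi^0$.}
Fix $j\geq 1$. Let $W_m$ be the coordinate ring of $\varphi^mN/\varphi^{m+j}N$, on which $\Pi$ acts by conjugation. These representations are defined over $\FF_q$, and the restriction of $W_m$ along $\varphi^m$ is isomorphic to $W_0$.

The associated sheaves have the same rank. Being essentially finite, they are semistable with numerically trivial Chern classes. Semistable sheaves with fixed Hilbert polynomial form a bounded family (\cite{Langer}, Theorem 4.2). Our sheaves therefore come from $\FF_q$-points of a single Quot scheme, and fall into finitely many isomorphism classes.

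So one representation $W$ is isomorphic to $W_m$ for infinitely many $m$. It is trivial on $\varphi^m\Pi^0$ for large $m$, and hence $W_0$ is trivial on $\Pi^0$. Since $N=\varprojlim_j N/\varphi^jN$, the claim follows. We now write $N$ additively.

\medskip\noindent
\textbf{Step 3:} \emph{Multiplication by $p$ on $N$ is injective, with finite cokernel.}
On $K=N[p]$ the Frobenius is injective, so the Verschiebung vanishes. The coordinate ring of $K$ is therefore the restricted enveloping algebra of its primitive elements (\cite{DG}, Chapter IV, \S3, No.\ 6). By Poincar\'e--Birkhoff--Witt, it is isomorphic as a coalgebra to the coordinate ring of a product of copies of $\alpha_p$. Cohomology with trivial coefficients depends only on this coalgebra, and $H^a(\alpha_p,k)\neq 0$ for all $a\geq 0$. Lemma \ref{cohomological dimension} thus forces $K=0$.

Next consider the Herbrand quotient of $\varphi$, the order of the cokernel divided by the order of the kernel. The exact sequence $0\ra N\ra N\ra N/pN\ra 0$ shows that it is defined on $Q=N/pN$ and equals one. The same then holds on the subgroups $\varphi^mQ$, which have finite index. Their intersection is zero, so for large $m$ the subgroup $\varphi^mQ$ meets the finite kernel of $\varphi$ trivially. Then $\varphi$ is bijective on $\varphi^mQ$, whence $\varphi^mQ=0$ and $Q$ is finite.

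It follows that the $N/p^jN$ form a $p$-divisible group. Each finite quotient of $N$ is killed by a power of $p$, so $N=\varprojlim N/p^jN$ is its Tate module.
\end{proof}

\begin{proposition}
\label{automorphisms exist}
Some connected finite \'etale covering $X'\ra X$ has $\dim\Aut^0_{X'/k}>0$.
\end{proposition}

\begin{proof}
The ring $R=\End(N)$ is a finite free $\ZZ_p$-algebra. Conjugation gives a continuous homomorphism $\rho:\pi_1(X,x)\ra R^\times$. Its image $\Gamma$ is a compact $p$-adic Lie group, with Lie algebra $\lieh\subset R[1/p]$. The endomorphism $\varphi\in R$ is injective, and thus invertible in the finite-dimensional algebra $R[1/p]$. Let $\theta$ be conjugation by this element. Then $\rho\circ\varphi=\theta\circ\rho$, so $\theta$ preserves $\Gamma$ and $\lieh$.

For a characteristic open subgroup $U\subset\Gamma$, the quotient $\Gamma/U$ of $\Pi$ is defined over $\FF_q$, with Frobenius $\theta$. The associated \'etale covering is a $T$-trivial variety over $\FF_q$, and its fiber over $x$ is this group scheme. By Proposition \ref{point bound}, the number of fixed points of $\theta^s$ in $\Gamma/U$ is at most $n!\,4^n(q^s+1)^n$. Such $U$ form a neighborhood basis, so $\theta^s$ has only finitely many fixed points in $\Gamma$, for each $s\geq 1$. Using the exponential map, we conclude that no eigenvalue of $\theta$ on $\lieh$ is a root of unity.

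We now argue as in Grothendieck's Monodromy Theorem. Let $\xi\in\lieh\otimes\overline{\QQ}_p$ be a generalized eigenvector for $\theta$, with eigenvalue $\lambda$. The powers $\xi^j$ lie in the generalized eigenspaces of $R\otimes\overline{\QQ}_p$ for the pairwise distinct numbers $\lambda^j$. Hence $\xi$ is nilpotent. The union of the generalized eigenspaces in $\lieh\otimes\overline{\QQ}_p$ is thus a set of nilpotent elements that is closed under brackets. Such a set generates a nilpotent associative algebra (\cite{Jacobson}, Chapter II, Theorem 1). So there is a non-zero $b\in R$ with $\lieh b=0$, and some characteristic open subgroup $U\subset\Gamma$ fixes $b$ under left multiplication.

Let $\Pi'\subset\Pi$ be the preimage of $U$, and set $X'=Y/\Pi'$. The subgroup $Z=b(N)$ is central in $\Pi'$. It is infinite, being a non-zero subgroup of $N$. Its left action on $\Pi/\varphi^m\Pi$ commutes with $\Pi'$, and so induces an action on
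$$
Y\times^{\Pi'}(\Pi/\varphi^m\Pi)=X'\times_{X,\Phi^m}X\simeq X'.
$$
The last isomorphism exists because $X'\ra X$ is \'etale and defined over $\FF_q$. The kernel of this action lies in $\varphi^m\Pi^0$, and these subgroups have trivial intersection. Hence $\Aut^0_{X'/k}$ contains finite quotients of $Z$ of arbitrarily large order. Being of finite type, it has positive dimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{covering}]
Over $k=\overline{\FF}_p$ we use induction on $n$, the case $n=0$ being trivial. By Proposition \ref{automorphisms exist} we may assume that $A=(\Aut^0_{X/k})_{\rm red}$ is non-trivial. A subgroup $\GG_a$ or $\GG_m$ would have a fixed point, and give a non-zero vector field with a zero. This is impossible, so $A$ is an abelian variety, by Chevalley's Theorem.

The induced homomorphism $A\ra\Alb_{X/k}$ has finite kernel, by the Nishi--Matsumura Theorem \cite{Matsumura}. Divide $\Alb_{X/k}$ by an abelian subvariety complementary to the image. This gives an equivariant morphism $f:X\ra C$ for which $A\ra C$ is an isogeny. By (T1) and (T2), the fiber $Z=f^{-1}(0)$ is $T$-trivial. By induction it has an \'etale covering by an abelian variety $A'$.

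The action map $A\times Z\ra X$ is a base-change of $A\ra C$. It therefore factors as a finite universal homeomorphism $A\times Z\ra X'$, followed by a finite \'etale covering $X'\ra X$. By topological invariance of the \'etale site, the covering $A\times A'\ra A\times Z$ descends to some $X''\ra X'$. Then $X''$ is $T$-trivial and universally homeomorphic to $A\times A'$. It is abelian by (T3), and Lemma \ref{hyperelliptic} applies.

Now let $k$ be any algebraically closed field of characteristic $p$. Spread $X$ out to a smooth projective family of $T$-trivial varieties over a finitely generated subring of $k$. A geometric fiber over a closed point has an \'etale covering by an abelian variety. This covering extends over the strict henselization of the base, and the given $k$-valued point of the base lifts to the strict henselization. By smooth and proper base-change, the resulting covering of $X$ is connected with $b_1=2n$. It is abelian by (T3).
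\end{proof}

%===========================================================
\section{Automorphisms that are trivial on the Lie algebra}
\label{Automorphisms}

Let $A$ be an abelian variety. Write $J_i\subset\End(A)$ for the two-sided ideal of endomorphisms that vanish on the Frobenius kernel $A[F^i]$. Then $J_1$ is the kernel of the action on $\Lie(A)$, and contains $p$. An element of $J_j$ factors over $F^j$, and thus maps $A[F^{i+j}]$ to $A[F^i]$. Hence $J_iJ_j\subset J_{i+j}$.

Since $k$ is perfect, every abelian variety $S$ has the form $S_i^{(p^i)}$. By functoriality of Frobenius, a homomorphism $A\ra S$ that vanishes on $A[F^i]$ can be written as
\begin{equation}
\label{factorization}
A\stackrel{f}{\longrightarrow}S_i\stackrel{F^i}{\longrightarrow}S.
\end{equation}
Recall that $S$ is \emph{superspecial} if $S[F]$ is a power of $\alpha_p$. It is then a product of supersingular elliptic curves (\cite{Oort}, Theorem 2). For $p\leq 3$ this means $S\simeq E^s$.

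\begin{lemma}
\label{prime order}
Let $h\in 1+J_i$ be an automorphism of prime order $r$, where $i\geq 1$, and set $S=\Image(1-h)$. Then $r=p$ and $i(p-1)\leq 2$. If $i(p-1)=2$, then $S$ is superspecial, the kernel of $1-h$ on $S$ is $S[F^i]$, and the idempotent
$$
e_h=1-\tfrac1p(1+h+\ldots+h^{p-1})
$$
belongs to $\End(A)$.
\end{lemma}

\begin{proof}
Set $s=\dim(S)\geq 1$. On $S$ we have $1+h+\ldots+h^{r-1}=0$, so $(1-h)^{r-1}$ is $r$ times an automorphism. Thus $1-h$ is an isogeny of $S$, of degree $r^{2s/(r-1)}$. Its kernel contains $S[F^i]$, which has order $p^{is}$. This gives $r=p$ and $i(p-1)\leq 2$.

Suppose equality holds. Then the kernel is $S[F^i]$, and $p$ vanishes on $S[F^2]$. Since $p=\Ver\circ F$, the Verschiebung vanishes on $S^{(p)}[F]$. So $S$ is superspecial.

Factor $1-h:A\ra S$ as in \eqref{factorization}. The restriction $f|S$ has degree one, so $e=(f|S)^{-1}\circ f$ is a retraction onto $S$. It vanishes on the abelian subvariety $\Image(1+h+\ldots+h^{p-1})$, because $1-h$ does. This subvariety and $S$ generate $A$, hence $e=e_h$.
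\end{proof}

For $p=3$ we have $\Aut(E)=C_3\rtimes C_4$. Fix generators $\omega$ and $\iota$ of the two cyclic groups, so that $\omega\iota=\iota\omega^2$. Note that $\omega$ acts trivially on the line $\Lie(E)$.

\begin{lemma}
\label{eisenstein}
Suppose $p=3$. Let $h$ be an automorphism of an abelian variety $S\neq 0$ that acts trivially on $\Lie(S)$ and satisfies $1+h+h^2=0$. Then $(S,h)$ is isomorphic to a power of $(E,\omega)$.
\end{lemma}

\begin{proof}
By Lemma \ref{prime order} we have $S\simeq E^s$, and in the factorization \eqref{factorization} of $\delta=h-h^2$ the map $f$ is an isomorphism. So every homomorphism $E\ra S$ that vanishes on $\Lie(E)$ is divisible on the left by $\delta$. For $x\in\Lambda=\Hom(E,S)$ we thus obtain elements
$$
x_+=\delta^{-1}(hx-x\omega^2)\quad\text{and}\quad x_-=\delta^{-1}(x\omega^2-h^2x)
$$
of $\Lambda$. They satisfy $x=x_++x_-$, as well as $hx_+=x_+\omega$ and $hx_-=x_-\omega^2$. It follows that
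$$
\Lambda=\Lambda_+\oplus\Lambda_+\iota,\quad\text{where}\quad\Lambda_+=\{x\in\Lambda\mid hx=x\omega\}.
$$
The case $(S,h)=(E,\omega)$ gives $\End(E)=\ZZ[\omega]\oplus\ZZ[\omega]\iota$. Hence $\Lambda=\Lambda_+\otimes_{\ZZ[\omega]}\End(E)$. Choose a basis of $\Lambda_+$ over the principal ideal domain $\ZZ[\omega]$. It is also a basis of $\Lambda$ over $\End(E)$, and so defines the desired equivariant isomorphism $E^s\ra S$.
\end{proof}

For a group $G$, write $G^2$ for the subgroup generated by the squares. It contains all commutators. It is central and of exponent dividing two if and only if $G$ satisfies the laws
\begin{equation}
\label{laws}
g^4=1\quad\text{and}\quad g^2h=hg^2.
\end{equation}

\begin{theorem}
\label{structure}
Let $G$ be a finite subgroup in the kernel of $\Aut(A)\ra\GL(\Lie(A))$. Then $G$ is a $p$-group, and the following holds:
\begin{enumerate}
\item For $p\geq 5$ the group $G$ is trivial.
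\item For $p=3$ it is elementary abelian. Moreover $A\simeq B\times E^s$, where $G$ acts trivially on $B$, and on each factor $E$ through a non-trivial character $G\ra\langle\omega\rangle$.
\item For $p=2$ it satisfies \eqref{laws}. Moreover there is a $G$-stable decomposition $A\simeq B\times E^s$, where $G^2$ acts trivially on $B$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first assertion and (i), which are due to \cite{RS}, follow at once from Lemma \ref{prime order}. Set $G_i=G\cap(1+J_i)$. From $J_iJ_j\subset J_{i+j}$ and $p\in J_1$ we see that $G_{i+1}$ contains $[G,G_i]$ and all $p$-th powers of elements from $G_i$.

Suppose $p=3$. The lemma gives $G_2=1$, so $G$ is elementary abelian. The commuting idempotents $e_h\in\End(A)$, $h\neq 1$ decompose $A$ into a product of $G$-stable factors, on each of which every $e_h$ is zero or one. On such a factor $S\neq 0$, each $h$ either acts trivially or satisfies $1+h+h^2=0$. Every character of the image of $G$ in $\Aut(S)$ that occurs in $H^1(S,\overline{\QQ}_\ell)$ is therefore injective. So this image is trivial or of order three. In the latter case Lemma \ref{eisenstein} applies, and (ii) follows.

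Suppose $p=2$. The lemma gives $G_3=1$. So $G_2$ is central, has exponent dividing two, and contains $G^2$. For non-trivial $z\in G^2$ we are in the case of equality with $i=2$. Thus the idempotents $e_z$ lie in $\End(A)$, commute with $G$, and have superspecial images. Let $B$ be the image of $\prod_z(1-e_z)$. The complementary factor is a product of direct factors of the $\Image(e_z)$, hence superspecial.
\end{proof}

Statement (iii) has a converse, up to purely inseparable isogeny:

\begin{proposition}
\label{converse}
Suppose $p=2$, and let $G\subset\Aut(A)$ be a finite subgroup satisfying \eqref{laws}. Assume that $\Image(1-g^2)$ is supersingular for all $g\in G$. Then there is a $G$-stable infinitesimal subgroup scheme $K\subset A$ such that $G$ acts trivially on $\Lie(A/K)$.
\end{proposition}

\begin{proof}
We may assume $d=|G|\geq 2$. Let $M$ be the covariant Dieudonn\'e module of the formal group of $A$. Its operators $\mathbf F$ and $\mathbf V$ satisfy $\mathbf{FV}=2$ and $M/\mathbf VM=\Lie(A)$. The quotients of $A$ by infinitesimal subgroup schemes correspond to the lattices in $M[1/2]$ that contain $M$ and are stable under $\mathbf F$ and $\mathbf V$.

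For $z\in G^2$ the element $(1-z)/2\in\QQ[G]$ is a central idempotent. Let $R\subset\QQ[G]$ be the order generated by $G$ and these idempotents. Set $x_g=g-1$, and consider the two-sided ideal $I=\sum_{g\neq 1}Rx_g$. The module
$$
M'=\sum_{j\geq 0}\mathbf V^{-j}I^jM\ \subset\ M[1/2]
$$
contains $M$, is stable under $\mathbf F$, $\mathbf V$ and $G$, and satisfies $IM'\subset\mathbf VM'$. It remains to show that $M'$ is bounded.

We first estimate the powers of $I$. Squares and commutators lie in $G^2$, so
$$
x_g^2=(g^2-1)-2x_g\in 2R\quad\text{and}\quad x_gx_h-x_hx_g=gh-hg\in 2R.
$$
In a product of $d$ letters $x_g$ with $g\neq 1$, some letter is repeated. Moving the two occurrences next to each other shows that the product lies in $2I^{d-2}$. Such products generate $I^d$ as a left ideal. By induction,
\begin{equation}
\label{powers}
I^{d-2+2j}\subset 2^jR\quad\text{for all } j\geq 0.
\end{equation}

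Now write $M[1/2]=M_1\oplus M_2$, where $M_1$ consists of the $G^2$-invariants and $M_2$ is the sum of the images of the $1-g^2$. The first summand decomposes into eigenspaces for sign characters of $G$, and $I$ acts on each of them by even integers. Since $2^j\mathbf V^{-j}M=\mathbf F^jM\subset M$, the projection of $M'$ to each eigenspace is bounded.

The summand $M_2$ is isoclinic of slope $1/2$, by assumption. So the operators $2^{\lfloor j/2\rfloor}\mathbf V^{-j}$ are uniformly bounded on it. By \eqref{powers}, the projection of $M'$ to $M_2$ is bounded as well.
\end{proof}

%===========================================================
\section{The classification}
\label{Classification}

Let $X$ be a $T$-trivial variety. By Theorem \ref{covering} and Lemma \ref{hyperelliptic} we have $X=A/G$, and Theorem \ref{structure} applies to the linear parts of $G$. We first deal with the translation parts.

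\begin{lemma}
\label{splitting}
Suppose $p\leq 3$, and write $A=B\times E^s$ as in Theorem \ref{structure}. For a suitable choice of origin, the action of $G$ is the product of a free action on $B$ and a linear action on $E^s$.
\end{lemma}

\begin{proof}
The linear parts respect the decomposition, so the action is a product. The group $E^s(k)$ is uniquely $p$-divisible and $G$ is a $p$-group, hence $H^1(G,E^s(k))=0$. So $G$ has a fixed point in $E^s$, which we take as origin. The action on $B=B\times\{0\}$ is then free, because the action on $A$ is.
\end{proof}

For $p=3$, identify $\FF_3$ with $\langle\omega\rangle$. A class $\chi\in H^1(C,\FF_3)$ on an abelian variety corresponds to a torsor $C_\chi\ra C$, and we set $E_\chi=(C_\chi\times E)/\FF_3$. The automorphism $\iota$ yields $E_\chi\simeq E_{-\chi}$ over $C$.

\begin{theorem}
\label{odd}
For $p\geq 5$, every $T$-trivial variety is abelian. For $p=3$, the assignment
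$$
(C,\{\FF_3\chi_1,\ldots,\FF_3\chi_s\})\longmapsto E_{\chi_1}\times_C\ldots\times_CE_{\chi_s}
$$
is a bijection from the isomorphism classes of abelian varieties $C$ with a finite multiset of lines in $H^1(C,\FF_3)$ to the isomorphism classes of $T$-trivial varieties. The projection to $C$ is the Albanese map.
\end{theorem}

\begin{proof}
The first statement follows from Theorem \ref{structure} (i). Suppose $p=3$. Given non-zero classes $\chi_1,\ldots,\chi_s$, let $G\subset\FF_3^s$ be the image of $\pi_1(C)$, and $B\ra C$ the corresponding \'etale isogeny. The fiber product is $X=(B\times E^s)/G$, which is $T$-trivial by Lemma \ref{hyperelliptic}. Every $T$-trivial variety arises in this way, by Theorem \ref{structure} (ii) and Lemma \ref{splitting}, with $C=B/G$.

It remains to recover the data from $X$. Since the $\chi_j$ are non-zero, we have $b_1(X)=2\dim(C)$. So the projection $f:X\ra C$ induces an isogeny $\Alb_{X/k}\ra C$. It has a section because $f$ does, and hence is an isomorphism. The local system $R^1f_*(\overline{\QQ}_\ell)$ is the direct sum of the $2s$ characters of order three attached to $\pm\chi_1,\ldots,\pm\chi_s$. It therefore determines the multiset of lines. The choice of origin in $C$ is irrelevant, because translations act trivially on $H^1(C,\FF_3)$.
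\end{proof}

We turn to $p=2$. The action on $\Lie(E)$ defines a surjection $\End(E)\ra\FF_4$.

\begin{theorem}
\label{two}
For $p=2$, the $T$-trivial varieties are exactly the quotients $(B\times E^s)/G$ by diagonal actions of finite groups of the following kind:
\begin{enumerate}
\item The action on $E^s$ is given by a homomorphism from $G$ to the kernel of $\GL_s(\End(E))\ra\GL_s(\FF_4)$.
\item We have $B=(B_1\times\ldots\times B_r)/K$, with abelian varieties $B_i$ and a finite subgroup scheme $K$. The action on $B$ is free, and the linear part of each $g\in G$ is induced by a sign change $(x_1,\ldots,x_r)\mapsto(\pm x_1,\ldots,\pm x_r)$.
\item For each $g\in G$, the idempotent $\pr_g$ of $\prod B_i$ that projects to the factors with negative sign satisfies
\begin{equation}
\label{kernel condition}
\pr_g(\Ver(K^{(2)}))\subset K.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
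Condition (i) says that $G$ acts linearly on $E^s$ and trivially on $\Lie(E^s)$. In the situation of (ii), the endomorphism $1-\bar g$ of $B$ is induced by $2\pr_g=\pr_g\circ\Ver\circ F$, and the preimage of $B[F]$ in $\prod B_i$ is $F^{-1}(K^{(2)})$. So \eqref{kernel condition} says that $\bar g$ acts trivially on $\Lie(B)$. By Lemma \ref{hyperelliptic}, all the listed quotients are $T$-trivial.

Conversely, write a given $T$-trivial variety as in Lemma \ref{splitting}. The linear action on $B$ factors over the elementary abelian group $G/G^2$. Take for the $B_i$ the images of the endomorphisms $\sum_g\epsilon(g)\bar g$ of $B$, where $\epsilon$ runs through the sign characters of $G$. The addition map $\prod B_i\ra B$ is an equivariant isogeny, which gives (ii). Conditions (i) and (iii) follow from the first paragraph.
\end{proof}

\begin{theorem}
\label{homeomorphism}
Suppose $p=2$. A hyperelliptic variety $A/G$ admits a finite universal homeomorphism onto a $T$-trivial variety if and only if $G$ satisfies \eqref{laws} and $\Image(1-\bar g^2)$ is supersingular for all $g\in G$.
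\end{theorem}

\begin{proof}
Suppose the conditions hold, and choose $K$ as in Proposition \ref{converse}. The action of $G$ descends to $A'=A/K$. It remains free, because $A\ra A'$ is bijective. So $A'/G$ is $T$-trivial, and $A/G\ra A'/G$ is a finite universal homeomorphism.

Conversely, let $A/G\ra X'$ be such a morphism with $X'$ being $T$-trivial. The covering $A\ra A/G$ descends to a $G$-covering $A'\ra X'$, and $A'$ is abelian by (T3). For a suitable origin, $A\ra A'$ is an equivariant isogeny. The conditions hold for $A'$ by Theorem \ref{structure} (iii), and they are invariant under such isogenies.
\end{proof}

%===========================================================
\section{Holonomy groups}
\label{Holonomy}

We now show that the restrictions in Theorem \ref{structure} are the only ones. From here on, $E'$ denotes an ordinary elliptic curve.

\begin{theorem}
\label{groups}
A finite group is the holonomy group of a $T$-trivial variety in characteristic three if and only if it is an elementary abelian $3$-group. It is the holonomy group of a $T$-trivial variety in characteristic two if and only if it satisfies \eqref{laws}.
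\end{theorem}

\begin{proof}
Only existence remains to be proved. For $p=3$, the surface $E_\chi$ attached to a non-zero $\chi\in H^1(E',\FF_3)$ has holonomy group $C_3$, and we take its powers.

Suppose $p=2$, and let $G$ satisfy \eqref{laws}. Embed the elementary abelian groups $G/G^2$ and $G^2$ into the groups of points of suitable powers $B_0$ and $B_1$ of $E'$. Let $G$ act on $B_0$ by translations. Consider the variety
$$
B_2=\{u:G\ra B_1\mid u(zg)=z+u(g)\text{ for all $z\in G^2$ and $g\in G$}\},
$$
which is isomorphic to a power of $B_1$. The group $G$ acts on it by $(hu)(g)=u(gh)$. Since $G^2$ is central, its non-trivial elements act by non-zero translations. Hence $G$ acts freely on $B_0\times B_2$.

Let $G$ act on $E^{|G|}$ by the regular permutation action, and set $A=B_0\times B_2\times E^{|G|}$. The action on $A$ is free and without translations, and each $\Image(1-\bar g^2)$ lies in the last factor. By Theorem \ref{homeomorphism}, some $T$-trivial variety has the same fundamental group as $A/G$. Its holonomy group is $G$, by Lemma \ref{hyperelliptic}.
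\end{proof}

To bound the order we need an analogue of the rank bound for free actions of elementary abelian groups on real tori, for which see \cite{Yalcin}.

\begin{lemma}
\label{rank}
Suppose $p=2$. If an elementary abelian $2$-group $H$ acts freely on an abelian variety $B$, then $|H|\leq 2^{\dim(B)}$.
\end{lemma}

\begin{proof}
We use induction on the dimension, the case $B=0$ being clear. Decompose $B$ up to isogeny according to the sign characters of $H$. This gives an equivariant quotient $B'\neq 0$ of $B$ by an abelian subvariety, on which each linear part acts as $\pm 1$.

The subgroup $H_+$ of elements with positive sign acts on $B'$ through translations by $2$-torsion points. So its orbits have at most $2^{\dim(B')}$ elements. An element with negative sign, if there is one, has a fixed point in $B'$, and the $H$-orbit of this point is an $H_+$-orbit. In either case, some $y\in B'$ has a stabilizer of index at most $2^{\dim(B')}$. This stabilizer acts freely on the fiber over $y$, to which the induction hypothesis applies.
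\end{proof}

\begin{theorem}
\label{bounds}
The holonomy group $G$ of an $n$-dimensional $T$-trivial variety satisfies $|G|\leq 3^{\lfloor n/2\rfloor}$ for $p=3$, and $|G|\leq 2^n$ for $p=2$. Both bounds are attained for every $n\geq 2$.
\end{theorem}

\begin{proof}
Write $A=B\times E^s$ as in Lemma \ref{splitting}. For $p=3$ the group $G$ embeds into both $B[3](k)$ and $\langle\omega\rangle^s$. So its rank is at most $\min(\dim(B),s)\leq n/2$. Equality in the bound holds for a product of $\lfloor n/2\rfloor$ surfaces $E_\chi$, with an additional elliptic curve if $n$ is odd.

Suppose $p=2$. The elementary abelian group $G^2$ acts faithfully on $E^s$. At most $s$ sign characters occur in the resulting isogeny decomposition, so $|G^2|\leq 2^s$. On $B$ it acts by translations, and $G/G^2$ acts freely on the abelian variety $B/G^2$. Lemma \ref{rank} gives $|G/G^2|\leq 2^{\dim(B)}$, and thus $|G|\leq 2^n$.

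By taking products, it suffices to attain this bound for $n=2$ and $n=3$. Recall that $\Aut(E)$ contains the quaternion group $Q=\langle i,j\rangle$. Automorphisms of $2$-power order of an elliptic curve act trivially on its Lie algebra. Choose a point $t\in E'$ of order four.

For $n=2$, take the quotient of $E'\times E$ by $(x,y)\mapsto(x+t,iy)$. This is a bielliptic surface from the list in \cite{BM}, with holonomy group $C_4$.

For $n=3$, consider the automorphisms
$$
a(x,y)=(x+t,y)\quad\text{and}\quad b(x,y)=(-x,y+t)
$$
of $E'\times E'$. They satisfy $a^4=b^4=1$ and $bab^{-1}=a^{-1}$, and generate a group $H=C_4\rtimes C_4$ that acts freely. Let $H$ act on $E$ via $a\mapsto i$ and $b\mapsto j$. The linear action on $E'\times E'$ factors over $Q/\langle i\rangle$. Hence
\begin{equation}
\label{quaternion threefold}
X_Q=(E'\times E'\times E)/H
\end{equation}
is a $T$-trivial threefold whose holonomy group is $Q$, of order eight.
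\end{proof}

For $p=3$ and $r\geq 2$, the bound rules out holonomy group $C_3^r$ in dimension $r+1$. Such examples are proposed in Section 5 of the arXiv version of \cite{Joshi}, but the action used there has fixed points when $r\geq 2$.

Recall that a variety is \emph{para-abelian} if it becomes an abelian variety after some ground field extension.

\begin{corollary}
\label{descent}
Let $X$ be an $n$-dimensional $T$-trivial variety over an arbitrary field $k$ of characteristic $p>0$. Then $X$ has a finite \'etale covering by a para-abelian variety over $k$ itself. The degree can be chosen to divide $2^n$ for $p=2$, to divide $3^{\lfloor n/2\rfloor}$ for $p=3$, and to be one for $p\geq 5$.
\end{corollary}

\begin{proof}
Write $X\otimes k^{\rm alg}=A/G$. By Lemma \ref{hyperelliptic}, the subgroup $\pi_1(A)$ is characteristic in the geometric fundamental group. We thus get an extension
$$
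1\longrightarrow G\longrightarrow\pi_1(X)/\pi_1(A)\longrightarrow\Gal(k^{\rm sep}/k)\longrightarrow 1.
$$
It splits, because $G$ is a $p$-group and the Galois group has $p$-cohomological dimension at most one (\cite{Serre}, Chapter I, \S3.4 and Chapter II, \S2.2). The preimage in $\pi_1(X)$ of a complement defines a covering of degree $|G|$ whose base-change to $k^{\rm alg}$ is $A$.
\end{proof}

%===========================================================
\section{Betti numbers, Picard schemes and liftability}
\label{Applications}

The ground field $k$ is again algebraically closed. By a lifting to characteristic zero we mean a proper flat model over a discrete valuation ring of mixed characteristic with residue field $k$. We may take the ring to be complete.

If a hyperelliptic variety $A/G$ lifts over such a ring or over $W_2=W_2(k)$, then so does the \'etale $G$-covering $A$. The lifting of $A$ is an abelian scheme, by \cite{MFK}, Proposition 6.15 and Grothendieck's Existence Theorem. The linear parts of $G$ lift to automorphisms of this abelian scheme.

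\begin{theorem}
\label{applications}
For $p\geq 3$, each $T$-trivial variety $X$ of dimension $n\geq 1$ has the following properties:
\begin{enumerate}
\item The Betti number $b_1(X)$ is non-zero.
\item It has a projective lifting to characteristic zero.
\item If $\Pic_{X/k}$ is reduced, then $X$ is abelian.
\item If $X$ lifts to $W_2$, then it is abelian.
\end{enumerate}
For $p=2$, each of these fails in every dimension $n\geq 3$. In (ii) there need not even be a proper lifting.
\end{theorem}

\begin{proof}
\textbf{Step 1:} \emph{Suppose $p\geq 3$.}
Abelian varieties lift projectively \cite{NO}. So by Theorem \ref{odd} we may assume that $p=3$ and $X=(B\times E^s)/G$ with $s\geq 1$. Let $f:X\ra C=B/G$ be the Albanese map. Then $H^1(C,\FF_3)\neq 0$, which gives (i).

For (ii), lift $C$ projectively. The \'etale covering $B\ra C$ lifts along with it. After a finite extension of the base ring, the elliptic curve with $j=0$ in characteristic zero has good reduction and carries an automorphism of order three. This provides a lifting of $(E,\omega)$. The quotient by $G$ of the product of these liftings is the desired model.

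For (iii), note that $\omega$ acts trivially on the line $H^1(E,\O_E)$. So $R^1f_*(\O_X)$ is free of rank $s$. Since $f$ has a section, the Leray spectral sequence gives $h^1(\O_X)=\dim(C)+s$. On the other hand $\dim\Pic_{X/k}=\dim(C)$, so the Picard scheme is non-reduced.

For (iv), suppose that $X$ lifts to $W_2$, and let $\mathfrak A$ be the resulting lifting of $A=B\times E^s$. Let $h\neq 1$ be a linear part. By Lemma \ref{prime order}, the subvariety $S=\Image(1-h)$ is an equivariant direct factor of $A$. Hence the free $W_2$-module $H_S=H^1_{\rm cris}(S/W_2)$ is an equivariant direct summand of
$$
H^1_{\rm cris}(A/W_2)=H^1_{\rm dR}(\mathfrak A/W_2).
$$
On the free submodule $H^0(\mathfrak A,\Omega^1_{\mathfrak A/W_2})$, the endomorphism $h-1$ is divisible by three, so its square vanishes. On $H_S$ we have $(h-1)^2=-3h$. Therefore the $H_S$-component of every global one-form vanishes modulo three. This contradicts $H^0(S,\Omega^1_S)\neq 0$.

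\medskip\noindent
\textbf{Step 2:} \emph{Suppose $p=2$.}
For (i) we imitate the flat three-manifold of Hantzsche and Wendt \cite{HW}. Let $A_1,A_2,A_3$ be non-zero powers of $E'$, of total dimension $n$, with points $t_i\in A_i$ of order two. The maps
$$
g(x,y,z)=(x+t_1,-y,-z)\quad\text{and}\quad h(x,y,z)=(-x,y+t_2,-z+t_3)
$$
are commuting involutions of $A_1\times A_2\times A_3$. Each of $g$, $h$ and $gh$ is a non-zero translation in one coordinate, so the action is free. Signs act trivially on the Lie algebra, hence the quotient is $T$-trivial. There are no non-zero invariants in the first $\ell$-adic cohomology, so $b_1=0$.

For (ii), take the product of the threefold \eqref{quaternion threefold} with an abelian variety of dimension $n-3$, and write it as $A/Q$. For the central involution $z\in Q$, the subvariety $\Image(1-\bar z)$ is one-dimensional. Given a lifting, the same holds on the generic fiber, as one sees on $\ell$-adic Tate modules. The group $Q$ acts faithfully on this elliptic curve, because $z$ acts as $-1$. This is impossible in characteristic zero.

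For (iii), let $t\in E'$ be the point of order two, and set $B=(E'\times E')/\langle(t,t)\rangle$. The involution $g$ of $B$ induced by $(x,y)\mapsto(x,-y)$ is trivial on $\Lie(B)$, because the isogeny is \'etale. So the quotient $X$ of $B\times E'$ by $(b,w)\mapsto(gb,w+t)$ is $T$-trivial. It has $b_1=4$. Thus it is non-abelian, and $\dim\Pic_{X/k}=2$.

Since $B$ is ordinary, we have $H^1(B,\O_B)=\Hom(T_2B,k)$, where $T_2B=\varprojlim B[2^j](k)$. This Tate module is the lattice in $\QQ_2^2$ with basis $(\frac12,\frac12)$ and $(\frac12,-\frac12)$, and $g$ interchanges the two vectors. The Leray spectral sequence for $X\ra E'/\langle t\rangle$ gives
$$
h^1(\O_X)=1+\dim H^1(B,\O_B)^g=2.
$$
Hence $\Pic_{X/k}$ is reduced. The same holds for products of $X$ with abelian varieties.

Finally, the failure of (iv) is well known, compare \cite{Joshi}, Section 3. The point $t$ lifts to a $2$-torsion section on the canonical lifting of $E'$. So the quotient of $E'\times E'^{\,n-1}$ by Igusa's involution $(x,y)\mapsto(x+t,-y)$ lifts to $W(k)$.
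\end{proof}

%===========================================================
\end{document}
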